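\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\jj}{\mathfrak j}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}

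\title{Quasi-$F$-split singularities are log canonical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that normal $\Q$-Gorenstein quasi-$F$-split singularities are log canonical, in every dimension and every positive characteristic. The same holds for pairs with standard coefficients less than one. We assume neither resolution of singularities, nor Cohen--Macaulayness, nor any condition on the index.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Quasi-$F$-splitting}, introduced by Yobuko \cite{Yob}, weakens $F$-splitting by replacing the structure sheaf with Witt vectors of finite length. It includes many singularities of birational geometry that are not $F$-pure, such as all two-dimensional klt singularities \cite{KTTWYY1}, and it can be tested on equations by Fedder-type criteria \cite{KTY1,KTY2}.

A basic theorem of Hara and Watanabe \cite{HW} says that normal $\Q$-Gorenstein $F$-pure singularities are log canonical. Their proof turns a splitting into a divisor and follows that divisor on birational models. A quasi-$F$-splitting is not described by a single divisor, and the analogous implication has been known only under additional hypotheses.

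Sato, Takagi, and Yoshikawa \cite[Theorem A]{STY} proved log canonicity for singularities that are quasi-$F^e$-split for \emph{every} $e$. For Gorenstein rings this stronger condition follows from quasi-$F$-splitting \cite[Theorem H]{KTTWYY3}. Baudin \cite[Theorem B]{Bau} showed that it does not follow in general, even when the canonical divisor is Cartier. He also proved \cite[Theorem D]{Bau} that a quasi-$F^e$-pure normal singularity $X$ is log canonical, provided that $mp^eK_X$ is Cartier for some $m$ prime to $p$ and that a prime-to-$p$ index cover of $X$ has a log resolution.

In this paper, we prove the implication without these hypotheses. Our results are as follows.

\begin{description}
\item[Log canonicity] \textup{}\\
Every $F$-finite normal $\Q$-Gorenstein quasi-$F$-split local domain is log canonical. More generally, a quasi-$F$-split pair $(X,\Delta)$ is log canonical if $K_X+\Delta$ is $\Q$-Cartier and the coefficients of $\Delta$ have the form $1-1/m$ (Theorem~\ref{thm:main}). This removes both the resolution hypothesis and the index hypothesis from \cite[Theorem D]{Bau}. The condition on the coefficients cannot simply be dropped (Example~\ref{eg:coeff}). We do not treat coefficient one or the numerically $\Q$-Cartier case, both of which \cite{STY} allows under its stronger splitting assumption.

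\item[Poles of Witt functionals] \textup{}\\
Let $R$ be a normal quasi-Gorenstein ring. To a homomorphism $\varphi\colon F_*W_n(R)\to R$ and a real valuation $w$ we attach a pole order $D_\varphi(w)$. We prove that the largest normalized value of $D_\varphi$ is at most $1-(1-1/p)^n$ times the largest normalized value of $-A$, where $A$ is the log discrepancy (Theorem~\ref{thm:pole}). A quasi-$F$-splitting satisfies $D_\varphi\ge -A$. Since the constant is less than one, this forces $A\ge0$.

\item[Perturbation of valuations] \textup{}\\
Our substitute for a resolution is the following statement. A valuation of finite log discrepancy can be moved so that the value of a given rational function increases, while the log discrepancy increases at most at about the same rate (Proposition~\ref{prop:move}). Together with compactness, this yields a maximum principle on the space of valuations.
\end{description}

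Several ingredients are adapted from earlier work. Log discrepancies of real valuations were defined through $p^{-e}$-linear maps by Canton \cite{Can}, and the defect of a $p$-basis used below is a version of Temkin's K\"ahler seminorm \cite{Tem}. Expanding a quasi-$F$-splitting along a $p$-basis underlies the Fedder-type criterion of \cite{KTY1}. Our expansion uses Serre's homomorphism \cite{Ser}, whose role in this theory goes back to \cite{Yob}. The passage to a graded ring in Section~\ref{sec:lc} is a local variant of the comparisons with section rings in \cite[Section 7]{KTTWYY2} and \cite[Section 3.1]{KTY2}.

\section{Preliminaries}

\subsection{Notation and terminology}
All rings other than rings of Witt vectors have characteristic $p>0$.
\begin{itemize}
\item $F$-finite Noetherian rings are excellent \cite{Kun}. An $F$-finite regular ring is strongly $F$-regular and has a $p$-basis Zariski locally.
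\item $W_n(B)$ is the ring of Witt vectors $(a_0,\dots,a_{n-1})$ over $B$, with Frobenius $F$, Verschiebung $V$, and Teichm\"uller lifts $[a]$. We have $FV=VF=p$.
\item A \emph{semivaluation} on a ring $B$ is a map $w\colon B\to\R\cup\{\infty\}$ with $w(1)=0$, $w(0)=\infty$, $w(ab)=w(a)+w(b)$, and $w(a+b)\ge\min\{w(a),w(b)\}$. It extends uniquely to the perfection of $B$. It is a \emph{valuation} if only $0$ has value $\infty$. If $w\geq 0$ and $\mathfrak a$ is an ideal, then $w(\mathfrak a):=\inf_{a\in\mathfrak a}w(a)$.
\item If $q$ is a power of $p$ and $L$ is a map between subsets of a perfect field, then $L^{1/q}$ is the map $a\mapsto L(a^q)^{1/q}$.
\item For $j\in\R$, we write $\{j\}:=j-\lfloor j\rfloor$.
\end{itemize}

\subsection{Quasi-\texorpdfstring{$F$}{F}-splitting}
Let $S$ be an $F$-finite Noetherian normal local domain. For a $\Q$-divisor $G$ on $\Spec S$, let $W_nS(G)$ be the module of Witt vectors $(a_i)$ with $a_i\in S(\lfloor p^iG\rfloor)$.

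\begin{defn}[\cite{Yob,KTTWYY1}]
Let $\Delta$ be a $\Q$-divisor with $\lfloor\Delta\rfloor=0$. The pair $(S,\Delta)$ is \emph{quasi-$F$-split} if, for some $n$, there is a $W_n(S)$-linear map $\varphi\colon F_*W_nS(p\Delta)\to S$ such that $\varphi(F\alpha)=a_0$ for all $\alpha=(a_i)\in W_nS(\Delta)$. The ring $S$ is quasi-$F$-split if $(S,0)$ is.
\end{defn}

We will use only that $\varphi$ is linear and that $\varphi(1)=1$.

\subsection{Log discrepancies of real valuations}
In this subsection, we express log discrepancies as operator norms. Let $w$ be a valuation on an $F$-finite field $K$. For a nonzero $K$-linear map $L\colon K^{1/q}\to K$, put
\[
\nu_w(L):=\sup\{w(a)-w(L(a))\mid L(a)\neq0\}\in(-\infty,\infty].
\]

\begin{lem}\label{lem:nu}
\begin{enumerate}
\item We have $\nu_w(L(a\,\cdot\,))=\nu_w(L)-w(a)$ for nonzero $a\in K^{1/q}$. If $L'\colon K^{1/q'}\to K$ is another such map, then $\nu_w(L\circ L'^{1/q})=\nu_w(L)+\nu_w(L')/q$.
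\item Suppose that the valuation ring $O$ of $w$ is an $F$-finite discrete valuation ring with uniformizer $\pi$. Then $L\colon K^{1/p}\to K$ generates the $O^{1/p}$-module $\Hom_O(O^{1/p},O)$ if and only if $\nu_w(L)=(1-1/p)w(\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the first formula and the inequality $\le$ in the second are clear. For $\ge$, evaluate at $ab/L'^{1/q}(b)$, where $a\in K^{1/q}$ and $b\in K^{1/qq'}$ nearly attain the two suprema.

For (2), every nonzero element of $K^{1/p}$ has the form $\pi^ka$ with $0\le w(a)\le(1-1/p)w(\pi)$. Hence $\nu_w\le(1-1/p)w(\pi)$ on $\Hom_O(O^{1/p},O)$. Some element attains this bound, because $\pi^{(p-1)/p}$ is part of an $O$-basis of $O^{1/p}$. Now use (1).
\end{proof}

\begin{conv}\label{conv}
Until the end of Section~\ref{sec:pole}, $R$ is an $F$-finite Noetherian normal domain with fraction field $K$, and $P:=\bigcup_eR^{1/p^e}$. We assume that the $R^{1/p}$-module $\Hom_R(R^{1/p},R)$ is generated by one element $T$. Then
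\[
T_e:=T\circ T^{1/p}\circ\dots\circ T^{1/p^{e-1}}
\]
generates $\Hom_R(R^{1/p^e},R)$. We extend $T_e$ to $K^{1/p^e}$ by linearity, and put $T_0:=\mathrm{id}$.

We cover the regular locus of $\Spec R$ by finitely many open sets $\Spec R[1/j_i]$, each of which has a $p$-basis contained in $R$, and we put $\jj:=(j_i)_i$. Every prime ideal containing $\jj$ has height at least two.

Let $\Val$ be the set of valuations on $K$ that are nonnegative on $R$, with the topology of pointwise convergence on $K^\times$. We define
\[
A(w):=\frac{p}{p-1}\nu_w(T),\qquad \Val^*:=\{w\in\Val\mid A(w)<\infty\}.
\]
The function $A$ is homogeneous of degree one. It is lower semicontinuous, being a supremum of continuous functions. By Lemma~\ref{lem:nu},
\begin{equation}\label{eq:Te}
\nu_w(T_e)=(1-p^{-e})A(w)\qquad(e\ge1).
\end{equation}
We write $w\ge v$ if $w(a)\ge v(a)$ for all $a\in R$.
\end{conv}

\begin{lem}\label{lem:test}
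\begin{enumerate}
\item There is a nonzero $c\in R$ such that $c\in T_e(R^{1/p^e})$ and $ca\in T_e(aR^{1/p^e})\cdot R^{1/p^e}$ for all $e$ and all $a\in R^{1/p^e}$.
\item For each nonzero $a\in R$, there are $e,k\ge1$ with $\jj^k\subseteq T_e(a^{1/p^e}R^{1/p^e})$.
\item For $C\ge0$, the set $\{w\in\Val\mid A(w)\le C,\ w(\jj)\le C\}$ is compact.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a nonzero $c_0\in T(R^{1/p})$ such that multiplication by $c_0$ on $R^{1/p}$ factors through a finite free $R$-module. Then $c_0J\subseteq T(J)R^{1/p}$ for every ideal $J\subseteq R^{1/p}$. We put $c:=c_0^2$ and use induction on $e$, the case $e=0$ being trivial. First,
\[
T_{e+1}(R^{1/p^{e+1}})\supseteq T(c^{1/p}R^{1/p})\supseteq c_0T(R^{1/p})\ni c.
\]
Next, let $a\in R^{1/p^{e+1}}$ and $J:=T_e^{1/p}(aR^{1/p^{e+1}})$. By induction, $c^{1/p}a\in JR^{1/p^{e+1}}$. Thus $c_0^{1+2/p}a\in T(J)R^{1/p^{e+1}}$, and $1+2/p\le2$.

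(2) Since each $R[1/j_i]$ is strongly $F$-regular, the ideal on the right becomes the unit ideal in it for $e\gg0$.

(3) By (2) and \eqref{eq:Te}, we have $0\le w(a)\le p^e(k+1)C$ on this set. It is therefore a closed subset of a product of compact intervals.
\end{proof}

We fix $c$ as in Lemma~\ref{lem:test}. The next lemma is a form of the subadditivity argument of \cite{ELS,Tak}.

\begin{lem}\label{lem:izumi}
Let $v\in\Val^*$ and $\theta>1$. Then $\theta u\ge v$ for all $u$ in a neighborhood of $v$ in $\Val$.
\end{lem}

\begin{proof}
Put $A^+:=\max\{A(v),0\}$. For $t>0$, let $\mathfrak b:=\{a\in R\mid v(a)\ge t-A^+\}$. As $\mathfrak b$ is finitely generated, the conditions $u(\mathfrak b)>t-A^+-1$ and $u(c)<v(c)+1$ define a neighborhood of $v$.

Take $u$ in it, a nonzero $a\in R$ with $v(a)>0$, and $r\in p^{-e}\Z$ with $rv(a)\ge t$. By \eqref{eq:Te}, we have $T_e(a^rR^{1/p^e})\subseteq\mathfrak b$. Hence $u(c)+ru(a)\ge u(\mathfrak b)$ by Lemma~\ref{lem:test}(1). Letting $r$ decrease to $t/v(a)$, we obtain
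\[
u(a)\ge\Bigl(1-\frac{A^++v(c)+2}{t}\Bigr)v(a).
\]
It suffices to take $t$ large.
\end{proof}

\section{Witt functionals}

\subsection{The defect of a \texorpdfstring{$p$}{p}-basis}
Let $y=(y_1,\dots,y_d)$ be a $p$-basis of $K$, and let $\partial_i:=y_i\,\partial/\partial y_i$. Let $\Pi_{y,m}\colon K^{1/p^m}\to K$ be the coefficient of $1$ with respect to the basis $\{y^{I/p^m}\mid 0\le I_i<p^m\}$. We write $\Pi_y:=\Pi_{y,1}$ and define the \emph{defect}
\[
\df_y(w):=\frac{p}{p-1}\nu_w(\Pi_y).
\]
It is nonnegative because $\Pi_y(1)=1$. Lemma~\ref{lem:nu} gives $\nu_w(\Pi_{y,m})=(1-p^{-m})\df_y(w)$. If we write $T=\Pi_y(g_y^{1/p}\,\cdot\,)$ with $g_y\in K^\times$, then
\begin{equation}\label{eq:def}
\df_y(w)=A(w)+\frac{w(g_y)}{p-1}.
\end{equation}

\begin{lem}\label{lem:defect}
Let $w\in\Val^*$.
\begin{enumerate}
\item We have $w(\partial_ia)\ge w(a)-\df_y(w)$ for all $a\in K$.
\item The infimum of $\df_y(w)$ over all $p$-bases $y$ is zero.
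\end{enumerate}
\end{lem}

\begin{proof}
Put $\dlog y:=\dlog y_1\wedge\dots\wedge\dlog y_d$. The Cartier operator on $\Omega^d_K$ does not depend on $y$, and it sends $a\dlog y$ to $\Pi_y(a^{1/p})\dlog y$. Thus, if $y'$ is another $p$-basis and $\dlog y'=J\dlog y$, then $\Pi_{y'}=J^{-1}\Pi_y(J^{1/p}\,\cdot\,)$. Hence $\df_{y'}(w)=\df_y(w)+w(J)$.

If $\partial_ia\ne0$, then replacing $y_i$ by $a$ gives a $p$-basis $y'$ with $J=\partial_ia/a$. Now (1) follows from $\df_{y'}(w)\ge0$.

If $\df_y(w)$ is within $\varepsilon$ of the infimum, the same formula gives $w(\partial_ia)\ge w(a)-\varepsilon$ for all $a$ and $i$. Since
\[
\Pi_y(a^{1/p})^p=\Bigl(\prod_i(1-\partial_i^{p-1})\Bigr)a,
\]
we get $\df_y(w)\le d\varepsilon$. This proves (2).
\end{proof}

\subsection{Pole orders}
For $\alpha=(a_0,\dots,a_{n-1})\in W_n(K)$ and a valuation $w$, put
\[
w(\alpha):=\min_i w(a_i)/p^{i+1}.
\]
Then $w([r^p]\alpha)=w(r)+w(\alpha)$ and $w(V\alpha)=w(\alpha)/p$.

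\begin{defn}
A \emph{Witt functional of length $n$} is an additive map $\varphi\colon W_n(K)\to K$ such that $\varphi([r^p]\alpha)=r\varphi(\alpha)$ for all $r\in K$. It is \emph{integral} if $\varphi(W_n(R))\subseteq R$. For $w\in\Val^*$, we put
\[
N_\varphi(w):=\sup\{w(\alpha)-w(\varphi(\alpha))\mid\varphi(\alpha)\ne0\},\qquad D_\varphi(w):=N_\varphi(w)-A(w).
\]
We call $D_\varphi(w)$ the \emph{pole order} of $\varphi$ along $w$. Both quantities are $-\infty$ if $\varphi=0$.
\end{defn}

Witt functionals kill $pW_n(K)$, and $D_{\varphi_1\pm\varphi_2}\le\max\{D_{\varphi_1},D_{\varphi_2}\}$. By localization, a $W_n(R)$-linear map $F_*W_n(R)\to R$ extends to an integral Witt functional.

Let $\varphi$ have length $n$, and let $\alpha\in W_{n-1}(K)$. We have $[(r+r')^p]\equiv[r^p]+[r'^p]$ modulo $p$. Hence $r^{1/p}\mapsto\varphi(V([r^p]\alpha))$ is a $K$-linear map $K^{1/p}\to K$, and there is a unique $\varphi'(\alpha)\in K$ with
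\[
\varphi(V([r^p]\alpha))=T\bigl((r\varphi'(\alpha))^{1/p}\bigr)\qquad(r\in K).
\]
By uniqueness, $\varphi'$ is a Witt functional of length $n-1$; it is zero if $n=1$. If $\varphi$ is integral, then so is $\varphi'$, because $T$ is a generator. Taking $r=1$, we obtain
\begin{equation}\label{eq:V}
w(\varphi(V\alpha))\ge w(V\alpha)-A(w)-D_{\varphi'}(w)/p.
\end{equation}

Fix a $p$-basis $y$. Consider the pairs $(m,I)$ with $1\le m\le n$ and $0\le I_i<p^m$, where we require $I\not\equiv0\pmod p$ if $m\ge2$. We put
\[
\ee_{m,I}:=V^{m-1}[y^I],\qquad N^y_\varphi(w):=\max_{(m,I)}\bigl(w(\ee_{m,I})-w(\varphi(\ee_{m,I}))\bigr).
\]

\begin{prop}\label{prop:usc}
Let $\varphi\neq0$ be a Witt functional.
\begin{enumerate}
\item We have $N^y_\varphi\le N_\varphi\le N^y_\varphi+\df_y$ on $\Val^*$.
\item The function $D_\varphi$ is real-valued, homogeneous of degree one, and upper semicontinuous on $\Val^*$.
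\item If $\varphi$ is integral, there is $C>0$ such that $D_\varphi(w)\le Cw(\jj)$ and $-A(w)\le Cw(\jj)$ for all $w\in\Val^*$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We construct the functionals dual to the $\ee_{m,I}$. Put
\[
\varphi_{1,I}(\alpha):=\Pi_y\bigl((y^{-I}a_0)^{1/p}\bigr).
\]
For $m\ge2$, choose $i$ with $p\nmid I_i$, and put
\[
s(\alpha):=\sum_{l=0}^{m-1}a_l^{p^{m-1-l}-1}\partial_ia_l,\qquad
\varphi_{m,I}(\alpha):=I_i^{-1}\,\Pi_{y,m}\bigl((y^{-I}s(\alpha))^{1/p^m}\bigr).
\]
The map $s$ is additive, since it is the contraction with $\partial_i$ of Serre's homomorphism $W_m(K)\to\Omega^1_K$ \cite[\S7]{Ser}. Moreover, $s([r^p]\alpha)=r^{p^m}s(\alpha)$. Thus $\varphi_{m,I}$ is a Witt functional.

We have $s(\ee_{m',I'})=I'_iy^{p^{m-m'}I'}$ for $m'\le m$, and $s(\ee_{m',I'})=0$ for $m'>m$. Hence $\varphi_{m,I}(\ee_{m',I'})$ is $1$ if $(m,I)=(m',I')$, and $0$ otherwise. By Lemma~\ref{lem:defect}(1), $w(s(\alpha))\ge p^mw(\alpha)-\df_y(w)$. Therefore
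\begin{equation}\label{eq:dual}
w(\varphi_{m,I}(\alpha))\ge w(\alpha)-w(\ee_{m,I})-\df_y(w),
\end{equation}
and this also holds for $m=1$.

A Witt functional $\chi$ vanishing on all the $\ee_{m,I}$ is zero. Indeed, suppose that $\chi$ vanishes on the image of $V^m$. Then $a^{1/p^m}\mapsto\chi(V^{m-1}[a])$ is $K$-linear. It vanishes on the basis $y^{I/p^m}$, because $V^{m-1}[y^{pI'}]=pV^{m-2}[y^{I'}]$ for $m\ge2$. So $\chi$ vanishes on the image of $V^{m-1}$, and descending induction on $m$ applies. Consequently,
\begin{equation}\label{eq:expand}
\varphi=\sum\varphi(\ee_{m,I})\,\varphi_{m,I},
\end{equation}
and (1) follows from \eqref{eq:dual}.

(2) By (1), \eqref{eq:def}, and Lemma~\ref{lem:defect}(2),
\[
D_\varphi(w)=\inf_y\Bigl(N^y_\varphi(w)+\frac{w(g_y)}{p-1}\Bigr).
\]
This is an infimum of continuous homogeneous functions, and it is finite by (1).

(3) Let $y\subseteq R$ be a $p$-basis of $R[1/j_i]$. Then $g_y$ is the product of $(y_1\cdots y_d)^{1-p}$ and a unit of $R[1/j_i]$. Hence
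\[
\frac{w(g_y)}{p-1}\le Cw(j_i)-w(y_1\cdots y_d)
\]
for a constant $C$. Since $\varphi$ is integral, $N^y_\varphi(w)\le w(y_1\cdots y_d)$. Thus $D_\varphi(w)\le Cw(j_i)$. Also $-A(w)\le Cw(j_i)$, by \eqref{eq:def} and $\df_y\ge0$. Now take the minimum over $i$.
\end{proof}

Where the pole order of $\varphi$ exceeds the contribution of $\varphi'$, it is computed locally by one rational function.

\begin{lem}\label{lem:local}
Let $v\in\Val^*$ and $t\in\R$ satisfy $D_{\varphi'}(v)/p<t<D_\varphi(v)$. Then there are $x\in K^\times$ and an open neighborhood $\cU\subseteq\Val$ of $v$ with the following properties.
\begin{enumerate}
\item If $\varphi_1(\alpha):=T((a_0/x)^{1/p})$, then $D_{\varphi-\varphi_1}<t$ on $\cU\cap\Val^*$.
\item Let $w\in\cU\cap\Val^*$. If one of the numbers $D_\varphi(w)$ and $(w(x)-A(w))/p$ exceeds $t$, then they are equal.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $y$ with $D_{\varphi'}(v)/p+\df_y(v)<t$. Let $\varphi_1$ be the sum of the terms with $m=1$ in \eqref{eq:expand}. By \eqref{eq:V} and Proposition~\ref{prop:usc}(1), we have $D_{\varphi-\varphi_1}(v)<t$. This inequality persists near $v$ by upper semicontinuity. Since $D_\varphi(v)>t$, the functional $\varphi_1$ is nonzero, so it has the form stated in (1). Finally, $D_{\varphi_1}(w)=(w(x)-A(w))/p$ by Lemma~\ref{lem:nu}(1), and (2) follows from the ultrametric inequality.
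\end{proof}

\section{Perturbation of valuations}

\subsection{Peak points}
For $v\in\Val$, let $H(v)$ be the set of semivaluations $w$ on $R$ with $w\ge v$. It is compact in the topology of pointwise convergence in $[0,\infty]$. For nonzero $z\in P$ and $s\ge0$, put
\[
H(v,z,s):=\{w\in H(v)\mid w(z)\ge v(z)+s\}.
\]

We use Berkovich's formula for the spectral radius \cite[Theorem 1.3.1]{Ber} in the following additive form. Let $B$ be a ring, and let $\rho\colon B\to\R\cup\{\infty\}$ satisfy $\rho(0)=\infty$, $\rho(1)=0$, $\rho(a-b)\ge\min\{\rho(a),\rho(b)\}$, and $\rho(ab)\ge\rho(a)+\rho(b)$. Then $\lim_k\rho(a^k)/k$ is the minimum of $w(a)$ over all semivaluations $w\ge\rho$ on $B$.

\begin{lem}\label{lem:expansion}
Let $t\in\R$. In the following, the sums are finite, $j\in\Z[1/p]_{\ge0}$, and $a_j\in P$.
\begin{enumerate}
\item Suppose that $H(v,z,s)\ne\emptyset$, and that $a\in P$ satisfies $w(a)>t$ for all $w\in H(v,z,s)$. Then $a=\sum a_jz^j$ with $v(a_j)+j(v(z)+s)>t$.
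\item Suppose that $a\in P[1/z]$ satisfies $w(a)>t$ for all $w\in H(v)$ with $w(z)\le v(z)+s$. Then $a=\sum a_jz^{-j}$ with $v(a_j)-j(v(z)+s)>t$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $\rho(a)$ be the supremum of $\min_j\{v(a_j)+j(v(z)+s)\}$ over all expansions $a=\sum a_jz^j$. A semivaluation $w$ on $P$ satisfies $w\ge\rho$ if and only if $w\in H(v,z,s)$. In particular $\rho(1)=0$, and Berkovich's formula applies. Since $P$ is perfect, $\rho(a^p)=p\rho(a)$. Hence $\rho(a)$ itself is the minimum of $w(a)$ on $H(v,z,s)$, which proves (1). The proof of (2) is the same, with $P[1/z]$ in place of $P$. There the set of semivaluations is nonempty because it contains $v$.
\end{proof}

\begin{defn}
A point $w$ of $H:=H(v,z,s)$ is a \emph{peak point} if, for every $a\in P$ and every real $t<w(a)$, there is $b\in R$ such that $w(b)<\infty$ and $w'(ab)>t+w(b)$ for all $w'\in H$.
\end{defn}

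The next proof is the usual construction of points of a Shilov boundary.

\begin{lem}\label{lem:peak}
If $f\in P$ is not identically $\infty$ on $H$, then the minimum of $w(f)$ on $H$ is attained at a peak point.
\end{lem}

\begin{proof}
Call a nonempty closed set $Z\subseteq H$ a \emph{face} if it has the following property. Whenever $a\in P$ has values $>t$ on $Z$, there is $b\in R$ with a constant finite value $t_b$ on $Z$ such that $w'(ab)>t+t_b$ for all $w'\in H$. The set $H$ is a face. By compactness, the intersection of a chain of faces is a face.

Let $Z$ be a face, and let $g\in R$ have finite minimum $\mu$ on $Z$. Then the set $Z_g$ where this minimum is attained is a face. Indeed, suppose that $a$ has values $>t$ on $Z_g$. By compactness, $ag^k$ has values $>t+k\mu$ on $Z$ for some $k$. If $b$ works for $ag^k$ on $Z$, then $bg^k$ works for $a$ on $Z_g$.

Replacing $f$ by a power, we may assume $f\in R$. By Zorn's lemma, $H_f$ contains a minimal face. Every $g\in R$ is constant on this face, so it consists of one point.
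\end{proof}

\subsection{Norms at peak points}
In this subsection, we show that the log discrepancy of a peak point of $H(v,z,s)$ exceeds $A(v)$ by at most $s$, provided that the leading term of $z$ comes from $K$.

\begin{prop}\label{prop:peak}
Let $v\in\Val^*$, and let $w$ be a peak point of $H(v,z,s)$ with $w(\jj)<\infty$.
\begin{enumerate}
\item We have $w\in\Val^*$. If $z\in R$, then $A(w)\le A(v)+s$.
\item Assume that $w(z-x)>w(z)$ for some $x\in K$. Let $L\colon K^{1/p^k}\to K$ be a nonzero $K$-linear map, and suppose that there are $C\in\R$ and $\sigma>0$ such that
\[
w(L(b))\ge\min\{v(b)-C,\ w(b)-\nu_w(L)+\sigma\}\qquad(b\in R^{1/p^k}).
\]
Then $\nu_w(L)+A(w)/p^k\le C+A(v)/p^k+s$.
\end{enumerate}
\end{prop}

\begin{proof}
Given $e\ge e_0$ and $q:=p^{e_0}$, Lemma~\ref{lem:test}(1) provides $c_e\in R^{1/p^e}$ with $T_{e-e_0}^{1/q}(c_e)=c^{1/q}$.

(1) Since $H(v,z,s)=H(v,z^p,ps)$, we may assume $z\in R$. Let $a\in R^{1/q}$ and $t<w(a)$. By the peak property and Lemma~\ref{lem:expansion}(1), there is $b\in R$ with $w(b)<\infty$ such that
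\[
ab=\sum a_jz^j,\qquad v(a_j)+j(v(z)+s)>t+w(b).
\]
For $e\gg0$, all the $a_j$ and $z^j$ lie in $R^{1/p^e}$, and
\[
b\,T_{e_0}(c^{1/q}a)=T_e(c_eab)=\sum z^{\lfloor j\rfloor}\,T_e(c_ea_jz^{\{j\}}).
\]
Since $w\ge v$ on $R$, the $j$-th term has $w$-value at least
\[
\lfloor j\rfloor(v(z)+s)+v(a_j)+\{j\}v(z)-\nu_v(T_e)\ \ge\ t+w(b)-s-\nu_v(T_e).
\]
Letting $e\to\infty$ and $t\to w(a)$, we obtain
\begin{equation}\label{eq:crude}
w(T_{e_0}(c^{1/q}a))\ge w(a)-A(v)-s\qquad(a\in R^{1/q}).
\end{equation}

Suppose that $w(a')=\infty$ for a nonzero $a'\in R$. Then $w$ is infinite on $T_{e_0}((ca')^{1/q}R^{1/q})$ for all $e_0$. By Lemma~\ref{lem:test}(2), this contradicts $w(\jj)<\infty$. Thus $w$ is a valuation. Now \eqref{eq:crude} gives $(1-1/q)A(w)-w(c)/q\le A(v)+s$, and we let $q\to\infty$.

(2) By (1), $A(w)$ and $\nu_w(L)$ are finite. Put
\[
\Theta_w:=\nu_w(L)+A(w)/p^k,\qquad \Theta_v:=C+A(v)/p^k,
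\]
and $L_e:=L\circ T_{e-k}^{1/p^k}$ for $e\ge k$. Then $\nu_w(L_e)=\Theta_w-A(w)/p^e$. For $b\in R^{1/p^e}$, the hypothesis gives
\begin{equation}\label{eq:Le}
w(L_e(b))\ge\min\{v(b)-\Theta_v,\ w(b)-\Theta_w+\sigma\}-o(1),
\end{equation}
where $o(1)$ is independent of $b$ and tends to $0$ as $e\to\infty$. After decreasing $\sigma$, we may assume $w(z-x)\ge w(z)+\sigma$.

Fix $\varepsilon>0$. We have $\nu_w(L_{e_0}(c^{1/q}\,\cdot\,))=\Theta_w-(A(w)+w(c))/q$. So for large $e_0$ there is a nonzero $a\in R^{1/q}$ with
\begin{equation}\label{eq:a}
w(L_{e_0}(c^{1/q}a))<w(a)-\Theta_w+\varepsilon.
\end{equation}
This inequality is unchanged if we multiply $a$ by a nonzero element of $R$. By the peak property and Lemma~\ref{lem:expansion}(1), we may therefore assume
\[
a=\sum a_jz^j,\qquad v(a_j)+j(v(z)+s)>w(a)-\varepsilon.
\]
In particular, $w(a_jz^j)>w(a)-\varepsilon$. Since $w(z^l-x^l)\ge lw(z)+\sigma$ for integers $l\geq 0$, we can write
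\[
a=\sum x^{\lfloor j\rfloor}a_jz^{\{j\}}+a',\qquad w(a')>w(a)-\varepsilon+\sigma.
\]
For $e\gg0$, it follows that
\[
L_{e_0}(c^{1/q}a)=L_e(c_ea)=\sum x^{\lfloor j\rfloor}L_e(c_ea_jz^{\{j\}})+L_e(c_ea').
\]
We estimate the sum by \eqref{eq:Le}, using $w(x)=w(z)\ge v(z)+s$, and we estimate the last term by $\nu_w(L_e)$. Letting $e\to\infty$ gives
\[
w(L_{e_0}(c^{1/q}a))\ge w(a)-\varepsilon-\max\{\Theta_v+s,\ \Theta_w-\sigma\}.
\]
By \eqref{eq:a}, we get $\Theta_w-2\varepsilon<\max\{\Theta_v+s,\Theta_w-\sigma\}$. As $\varepsilon$ is arbitrary, $\Theta_w\le\Theta_v+s$.
\end{proof}

\begin{cor}\label{cor:peak}
Let $v$ and $w$ be as in Proposition~\ref{prop:peak}, and assume $w(z-x)>w(z)$ for some $x\in K$. Then $A(w)\le A(v)+s$. Moreover, if $\varphi$ is an integral Witt functional with $D_\varphi(w)>D_{\varphi'}(w)/p$, then
\[
N_\varphi(w)\le N_\varphi(v)+(1-1/p)s.
\]
\end{cor}

\begin{proof}
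The first assertion is Proposition~\ref{prop:peak}(2) with $k=0$, $L=\mathrm{id}$, and $C=0$.

For the second, define $\chi\colon K^{1/p}\to K$ by $\chi(b):=\varphi([b^p])$. This map need not be additive. It sends $R^{1/p}$ into $R$, and $u(\chi(b))\ge u(b)-N_\varphi(u)$ for $u=v,w$. By Lemma~\ref{lem:local}(1) applied at $w$, there are a $K$-linear map $L\colon K^{1/p}\to K$ and $\sigma>0$ such that
\[
\nu_w(L)=N_\varphi(w),\qquad w(\chi(b)-L(b))\ge w(b)-N_\varphi(w)+\sigma.
\]

Put $\chi_1:=\chi$ and $\chi_k:=\chi\circ\chi_{k-1}^{1/p}$. Define $L_k$ from $L$ in the same way, and put $\gamma_k:=1+p^{-1}+\dots+p^{1-k}$. Then $\nu_w(L_k)=\gamma_kN_\varphi(w)$. We have
\[
\chi_k-L_k=(\chi-L)\circ\chi_{k-1}^{1/p}+L\circ(\chi_{k-1}^{1/p}-L_{k-1}^{1/p}),
\]
so induction on $k$ yields
\[
w(\chi_k(b)-L_k(b))\ge w(b)-\nu_w(L_k)+\sigma/p^{k-1}.
\]
For $b\in R^{1/p^k}$ we have $\chi_k(b)\in R$, and thus
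\[
w(\chi_k(b))\ge v(\chi_k(b))\ge v(b)-\gamma_kN_\varphi(v).
\]
Proposition~\ref{prop:peak}(2) therefore applies to $L_k$ and gives
\[
\gamma_kN_\varphi(w)+A(w)/p^k\le\gamma_kN_\varphi(v)+A(v)/p^k+s.
\]
Now let $k\to\infty$.
\end{proof}

\subsection{Perturbation along a rational function}
A rational function $x$ is usually not in $P$, so Corollary~\ref{cor:peak} does not apply to it directly. We replace $x$ by a suitable monomial, which we then approximate by an element of $P$.

\begin{prop}\label{prop:move}
Let $v\in\Val^*$, $x\in K^\times$, $f\in P\setminus\{0\}$, and $\mu>0$ satisfy $v(x)>\mu v(f)$. Let $\cU$ be a neighborhood of $v$, and let $\varepsilon>0$. Then there is $w\in\cU\cap\Val^*$ with $w\ge v$ such that $t:=w(x)-v(x)$ has the following properties.
\begin{enumerate}
\item $t>\mu(w(f)-v(f))\ge0$.
\item $A(w)\le A(v)+(1+\varepsilon)t$.
\item $N_\varphi(w)\le N_\varphi(v)+(1-1/p)(1+\varepsilon)t$ for every integral Witt functional $\varphi$ with $D_\varphi(w)>D_{\varphi'}(w)/p$.
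\end{enumerate}
\end{prop}

\begin{proof}
Replacing $f$ by a power and rescaling $\mu$, we may assume $f\in R$. Write $x=r_1/r_2$ with $r_1,r_2\in R$, and put $r_3:=f$ and $r:=r_1r_2r_3$. For $w\in H(v)$, let
\[
\tau(w):=(w(r_i)-v(r_i))_{i=1,2,3},\qquad |\tau(w)|:=w(r)-v(r).
\]
We multiply $r_1$ and $r_2$ by a common factor so that $r\in\jj$, and so that $r$ is divisible by finitely many elements of $R$ whose values define a neighborhood of $v$ inside $\cU$. Then every valuation $w\in H(v)$ with $|\tau(w)|$ small lies in $\cU$.

Let $\Sigma$ be the set of limits of $\tau(w)/|\tau(w)|$, where $w\in H(v)$ and $0<|\tau(w)|\to0$. It is a compact subset of the standard simplex in $\R^3$. We regard a vector $m\in\R^3$ as a linear form on $\R^3$. For $m\in\Z[1/p]^3$, we write $r^m:=\prod r_i^{m_i}$.

\emph{Step 1. If $m\in\Z[1/p]^3$ is positive on $\Sigma$, then there is $z_m\in P$ such that $w(z_m-r^m)>w(r^m)$ for all $w\in H(v)$ with $|\tau(w)|$ small.}

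By compactness, there are $s_0>0$ and $\kappa\in\Z[1/p]_{>0}$ such that $m(\tau(w))\ge\kappa|\tau(w)|$ whenever $|\tau(w)|\le s_0$. For these $w$, the element $Y:=r^m/r^\kappa$ of $P[1/r]$ satisfies $w(Y)\ge v(Y)$. By Lemma~\ref{lem:expansion}(2),
\[
Y=\sum a_jr^{-j},\qquad v(a_j)-j(v(r)+s_0)>v(Y)-\kappa s_0/2.
\]
Put $z_m:=\sum_{j\le\kappa}a_jr^{\kappa-j}$. If $j>\kappa$ and $s:=|\tau(w)|\le s_0$, then
\[
w(a_jr^{\kappa-j})>v(r^m)-\kappa s_0/2+j(s_0-s)+\kappa s\ge v(r^m)+\kappa s_0/2.
\]
This exceeds $w(r^m)=v(r^m)+m(\tau(w))$ when $s$ is small, which proves Step~1. In particular, $w(z_m)-v(z_m)=m(\tau(w))$ for such $w$.

\emph{Step 2. Choice of the monomials.}

Put $\ell_1:=(1,-1,0)$ and $\ell_0:=(1,-1,-\mu)$. Considering $\theta v$ with $\theta\to1^+$, we see that $\ell_0$ is positive at some point of $\Sigma$. A compact convex set is the closed convex hull of its exposed points \cite[Theorem 18.6]{Roc}. Hence there are $\xi\in\Sigma$ with $\ell_0(\xi)>0$ and a linear form $\ell$ that is nonnegative on $\Sigma$ and vanishes there only at $\xi$. Note that $\ell_1(\xi)>0$.

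For $k\gg0$, we have $\ell_1+k\ell\ge\ell_1(\xi)/2$ on $\Sigma$. By Dirichlet's theorem, we can choose $k$ arbitrarily large with $k\ell$ arbitrarily close to $\Z^3$. Thus there is $m\in\Z^3$ that is positive on $\Sigma$ and satisfies $m(\xi)<(1+\varepsilon)\ell_1(\xi)$.

Take $C$ with $Cm\ge2$ on $\Sigma$. For $m''=Cm+\ell$, the only point $\xi'\in\R_{\ge0}\Sigma$ satisfying
\begin{equation}\label{eq:xi}
m(\xi')\ge m(\xi),\qquad m''(\xi')\le m''(\xi)
\end{equation}
is $\xi$. We now take instead $m''\in\Z[1/p]^3$ close to $Cm+\ell$. Then $m':=m''-(1,1,1)$ is positive on $\Sigma$. By compactness, every $\xi'\in\R_{\ge0}\Sigma$ satisfying \eqref{eq:xi} is close to $\xi$, and hence satisfies
\begin{equation}\label{eq:xi2}
\ell_0(\xi')>0,\qquad m(\xi)<(1+\varepsilon)\ell_1(\xi').
\end{equation}

\emph{Step 3. Construction of $w$.}

Choose $u_i\in H(v)$ with $t_i:=|\tau(u_i)|\to0$ and $\tau(u_i)/t_i\to\xi$, and put $s_i:=m(\tau(u_i))$. For large $i$, we have $u_i\in H(v,z_m,s_i)$. By Lemma~\ref{lem:peak}, there is a peak point $w_i$ of this set minimizing the value of $z_{m'}r$. Comparing with $u_i$, we get
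\[
\bigl(w_i(z_{m'})-v(z_{m'})\bigr)+|\tau(w_i)|\le m''(\tau(u_i)).
\]
The first summand is nonnegative, so $|\tau(w_i)|=O(t_i)$. In particular, $w_i(\jj)<\infty$, and Step~1 applies to $w_i$ for large $i$. It gives
\[
m(\tau(w_i))\ge m(\tau(u_i)),\qquad m''(\tau(w_i))\le m''(\tau(u_i)).
\]
After passing to a subsequence, $\tau(w_i)/t_i$ converges to a point $\xi'\in\R_{\ge0}\Sigma$ satisfying \eqref{eq:xi}. By \eqref{eq:xi2}, for large $i$ we have
\[
\ell_0(\tau(w_i))>0,\qquad s_i<(1+\varepsilon)\ell_1(\tau(w_i)).
\]
Put $w:=w_i$, so that $t=\ell_1(\tau(w))$. The first inequality is (1). Since $m$ is an integer vector, $r^m\in K$. Hence (2) and (3) follow from the second inequality and Corollary~\ref{cor:peak}.
\end{proof}

\section{Poles of Witt functionals}\label{sec:pole}

Fix a nonzero $f_0\in\jj$. Let $\delta_R$ be the least nonnegative real number such that $-A(w)\le\delta_Rw(f_0)$ on $\Val^*$. For an integral Witt functional $\varphi$, let $\delta_\varphi$ be the least nonnegative real number such that $D_\varphi(w)\le\delta_\varphi w(f_0)$ on $\Val^*$. These numbers exist by Proposition~\ref{prop:usc}(3).

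\begin{thm}\label{thm:pole}
Let $\varphi$ be an integral Witt functional of length $n$. Then
\[
\delta_\varphi\le\bigl(1-(1-1/p)^n\bigr)\delta_R.
\]
\end{thm}

\begin{cor}\label{cor:A}
If there is an integral Witt functional $\varphi$ with $\varphi(1)=1$, then $A(w)\ge0$ for all $w\in\Val$.
\end{cor}

\begin{proof}
We have $N_\varphi\ge0$, that is, $D_\varphi\ge-A$. Hence $\delta_R\le\delta_\varphi$, and Theorem~\ref{thm:pole} forces $\delta_R=0$.
\end{proof}

The rest of this section proves Theorem~\ref{thm:pole}.

\begin{conv}\label{conv:psi}
We assume $\varphi\ne0$, and put $\beta:=(p-1)\delta_{\varphi'}$. On $\Val^*$, we define
\[
\psi:=pD_\varphi+A,\qquad E:=p(p-1)D_\varphi.
\]
Both functions are homogeneous of degree one, and
\begin{equation}\label{eq:E}
E=(p-1)(\psi-A)=p(\psi-N_\varphi).
\end{equation}
If $E(w)>\beta w(f_0)$, then $D_\varphi(w)>D_{\varphi'}(w)/p$. Thus, whenever $\beta v(f_0)<\beta'<E(v)$, Lemma~\ref{lem:local} gives $x\in K^\times$ and an open neighborhood $\cU$ of $v$ such that, for $w\in\cU\cap\Val^*$,
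\begin{equation}\label{eq:local}
E(w)>\beta'\ \text{ or }\ (p-1)(w(x)-A(w))>\beta'\quad\Longrightarrow\quad\psi(w)=w(x).
\end{equation}
For nonzero $f\in f_0P$, we put
\[
\lambda(f):=\sup\{\psi(w)/w(f)\mid w\in\Val^*,\ 0<\psi(w)\le E(w)\},
\]
with $\lambda(f):=0$ if the set is empty. By Proposition~\ref{prop:usc}(3), the denominators are positive and $\lambda(f)<\infty$.
\end{conv}

\subsection{A maximum principle}
We first show that the bound $\psi(w)\le\lambda(f)w(f)$ holds on a larger set than the one that defines $\lambda(f)$.

\begin{lem}\label{lem:compact}
Let $f\in f_0P$ be nonzero, $\beta_1>\beta$, and $M>0$. Then
\[
\cS(f,\beta_1,M):=\{w\in\Val^*\mid w(f)=1,\ E(w)\ge\beta_1,\ \psi(w)\le ME(w)\}
\]
is compact, and $\psi$ is continuous on it.
\end{lem}

\begin{proof}
Denote this set by $\cS$. On $\cS$ we have $w(\jj)\le w(f_0)\le1$. So $E$ is bounded above, and hence so is $A\le\psi\le ME$. By Lemma~\ref{lem:test}(3), the closure of $\cS$ is compact and lies in $\Val^*$.

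Let $v$ be in this closure. Then $v(f)=1$, and $E(v)\ge\beta_1$ by upper semicontinuity. By \eqref{eq:local} with $\beta<\beta'<\beta_1$, we have $\psi(w)=w(x)$ for all $w\in\cS\cup\{v\}$ near $v$. This proves the continuity. Together with the upper semicontinuity of $E$, it also gives $\psi(v)\le ME(v)$.
\end{proof}

\begin{prop}\label{prop:max}
Let $f\in f_0P$ be nonzero. If $w_0\in\Val^*$ satisfies $E(w_0)>\beta w_0(f)$, then $\psi(w_0)\le\lambda(f)w_0(f)$.
\end{prop}

\begin{proof}
Since $E(w_0)>0$, we have $w_0(f)>0$. We may assume $w_0(f)=1$ and $\psi(w_0)>0$. Put $\beta_1:=E(w_0)$, and choose $M>1$ with $w_0\in\cS:=\cS(f,\beta_1,M)$. For $\kappa>0$, the upper semicontinuous function $\psi+\kappa E$ attains its maximum on $\cS$ at some point $v$.

It suffices to prove $\psi(v)\le E(v)$. Indeed, $\psi(v)\ge\psi(w_0)-\kappa\sup_\cS E$, so letting $\kappa\to0$ then gives $\lambda(f)\ge\psi(w_0)$.

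Suppose that $\psi(v)>E(v)$. Choose $0<\mu<\psi(v)$ and $\varepsilon>0$ such that $\gamma:=1-(p-1)\varepsilon$ satisfies
\[
\gamma M\ge1,\qquad \gamma\mu\ge E(v),\qquad (1+\kappa\gamma)\mu>\psi(v)+\kappa E(v).
\]
Take $x$ and $\cU$ as in \eqref{eq:local}, with $\beta<\beta'<\beta_1$. Then $v(x)=\psi(v)>\mu v(f)$. Let $w$ and $t$ be given by Proposition~\ref{prop:move}, with $w$ very close to $v$. By part (2) of that proposition,
\[
(p-1)(w(x)-A(w))\ge E(v)-(p-1)\varepsilon t>\beta'>\beta w(f_0).
\]
Hence $\psi(w)=w(x)=\psi(v)+t$ and $E(w)>\beta w(f_0)$. Thus part (3) applies. By \eqref{eq:E} and part (1), we obtain
\[
E(w)\ge E(v)+pt-(p-1)(1+\varepsilon)t=E(v)+\gamma t,\qquad w(f)<1+t/\mu.
\]
The three conditions on $\gamma$ now give
\[
\psi(w)\le ME(w),\qquad E(w)\ge E(v)w(f),\qquad (\psi+\kappa E)(w)>(\psi+\kappa E)(v)\,w(f).
\]
So $w/w(f)$ lies in $\cS$ and contradicts the maximality of $v$.
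\end{proof}

\subsection{Proof of the pole bound}
The next proposition is where we use that the poles of $\varphi$ lie over a subset of codimension at least two.

\begin{prop}\label{prop:hartogs}
We have $\lambda(f_0)\le\beta$.
\end{prop}

\begin{proof}
Suppose not, and fix $\beta<\beta'<\beta_1<\lambda(f_0)$. Put
\[
Z:=\{w\in\Val^*\mid w(f_0)=1,\ \beta_1\le\psi(w)\le E(w)\}
\]
and
\[
\cF:=\{f\in f_0P\setminus\{0\}\mid\lambda(f)>\beta_1\}.
\]
Then $f_0\in\cF$, and $Z$ is compact by Lemma~\ref{lem:compact}. For $f\in\cF$ we have $w(f)\ge w(f_0)$, so $\lambda(f)$ is the supremum of $\psi(w)/w(f)$ on $Z$.

\emph{Step 1. Each $v\in Z$ has an open neighborhood $\cU_v\subseteq\Val$ and an element $x_v\in K^\times$ such that $\psi(w)=w(x_v)$ on $Z\cap\cU_v$ and}
\begin{equation}\label{eq:open}
u(x_v)\le\lambda(f)u(f)\qquad(u\in\cU_v,\ f\in\cF).
\end{equation}

Take $x_v:=x$ and $\cU$ as in \eqref{eq:local}. Write $x=h/h'$ with $h\in R$ and $h'\in\jj$. After multiplying $h$ and $h'$ by a common factor, we find $0<s_0<(\beta_1-\beta')/(p-1)$ such that every valuation $w\ge v$ with $w(h')<v(h')+s_0$ lies in $\cU$. By Lemma~\ref{lem:izumi}, there are $\theta>1$ and an open neighborhood $\cU_v\subseteq\cU$ of $v$ such that
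\[
\theta u\ge v,\qquad \theta u(h)<v(h)+s_0\qquad(u\in\cU_v).
\]

Suppose that \eqref{eq:open} fails for some $u$ and $f$, and put $u':=\theta u$. Choose $\mu\in\Z[1/p]$ with $\mu>\lambda(f)$ and $u'(x)>\mu u'(f)$. Put $s:=u'(h)-v(h)\in[0,s_0)$. Let $w$ be a peak point of $H(v,h,s)$ minimizing the value of $h'f^\mu$. Since $u'\in H(v,h,s)$, we have
\[
w(h)\ge u'(h),\qquad w(h')+\mu w(f)\le u'(h')+\mu u'(f).
\]
By Proposition~\ref{prop:peak}(1), $w\in\Val^*$ and $A(w)\le A(v)+s$. Subtracting the two inequalities gives
\begin{equation}\label{eq:bad}
w(x)>\mu w(f).
\end{equation}
Moreover, $\mu u'(f)<u'(x)$ and $\mu w(f)\ge\lambda(f)v(f)\ge v(x)$. Therefore
\[
w(h')-v(h')\le u'(h')-v(h')+u'(x)-v(x)=s.
\]
Thus $w\in\cU$ and $w(x)\ge v(x)\ge\beta_1$. Using $E(v)\ge v(x)$, we get
\begin{align*}
(p-1)(w(x)-A(w))&\ge E(v)+(p-1)(w(x)-v(x))-(p-1)s\\
&>w(x)-(\beta_1-\beta')\ \ge\ (\beta'/\beta_1)\,w(x)\ \ge\ \beta'.
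\end{align*}
By \eqref{eq:local}, $\psi(w)=w(x)$, and the left-hand side above is $E(w)$. By \eqref{eq:bad} and $\mu>\beta_1$, we have $E(w)>\beta w(f)$. Proposition~\ref{prop:max} now gives $w(x)\le\lambda(f)w(f)$, contrary to \eqref{eq:bad}.

\emph{Step 2. Reduction to finitely many divisorial valuations.}

Inequality \eqref{eq:open} is homogeneous, so it holds on the open cone $\widetilde\cU_v:=\R_{>0}\cU_v$. For nonzero $a\in R$, we can bound $u(a)/u(f_0)$ from both sides by rational numbers close to $v(a)$. In this way we find finitely many $b_l\in K^\times$ with $v(b_l)>0$ such that
\begin{equation}\label{eq:cone}
\{u\in\Val\mid u(f_0)>0,\ u(b_l)\ge0\text{ for all }l\}\subseteq\widetilde\cU_v.
\end{equation}
We add to the $b_l$ the elements $x_v$, $f_0^k/x_v$, and $j_i^k/f_0$ for a large $k$. This is allowed because $v(\jj)>0$, by Proposition~\ref{prop:usc}(3).

Let $R_v$ be the normalization of $R[b_l]_l$, which has finite type over $R$. To each height one prime of $R_v$ containing $x_v$ we attach its valuation $u$, normalized by $u(x_v)=1$. It satisfies $u\in\widetilde\cU_v$ and $u(\jj)>0$. Since $R_v$ is normal, every $w\in\Val$ that is nonnegative on $R_v$ satisfies
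\[
w(f)\ge\bigl(\min_u u(f)\bigr)\,w(x_v)\qquad(f\in P\setminus\{0\}),
\]
where $u$ runs through these finitely many valuations.

Cover $Z$ by finitely many of the open sets $\{w\in\cU_v\mid w(b_l)>0\text{ for all }l\}$. Let $u_1,\dots,u_r$ be the valuations obtained from them, listed with repetitions. Let $x_i$ and $\widetilde\cU_i$ be the function and the cone from which $u_i$ arises. For $f\in\cF$, the last display gives $\lambda(f)\min_iu_i(f)\le1$, and \eqref{eq:open} gives the opposite inequality. Hence
\[
I(f):=\{i\mid\lambda(f)u_i(f)=1\}
\]
is the nonempty set of indices minimizing $u_i(f)$.

\emph{Step 3. The contradiction.}

Choose $f_1\in\cF$ such that $I(f_1)$ has the least cardinality, and fix $i\in I(f_1)$. Let $\pp\subseteq R$ be the center of $u_i$.

Suppose that $f\in\cF$ and $i\in I(f)$. Choose $k>0$ with $f^k\in R$ and $l:=ku_i(f)\in\Z$, and put $g:=f^k/x_i^l$. Then $u_i(g)=0$, and $w(g)\ge0$ for all $w\in\widetilde\cU_i$ by \eqref{eq:open}. We claim that the residue $\bar g$ of $g$ at $u_i$ is algebraic over the residue field $k(\pp)$.

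As in \eqref{eq:cone}, there are finitely many $b'_j\in K^\times$ with $u_i(b'_j)>0$ such that every $w\in\Val$ that is positive on all $b'_j$ lies in $\widetilde\cU_i$. If $\bar g$ were transcendental, the residue map of $u_i$ would send the Noetherian domain $R[b'_j,g^{-1}]$ onto the polynomial ring $(R/\pp)[\bar g^{-1}]$. The $b'_j$ and $g^{-1}$ would then generate a proper ideal. So some discrete valuation $w\in\Val$ would be positive on all of them. This gives $w\in\widetilde\cU_i$ and $w(g)<0$, which is impossible. The claim follows.

Now let $a,a'\in R$ be nonzero elements with $u_i(a)=u_i(a')$. For $e\gg0$, the elements $f:=f_1a^{1/p^e}$ and $f':=f_1a'^{1/p^e}$ lie in $\cF$, and $I(f)$ and $I(f')$ are contained in $I(f_1)$. By minimality, both sets equal $I(f_1)$. We apply the claim to $f$ and $f'$, with the same $k$ divisible by $p^e$, and take the quotient. It follows that the residue of $a/a'$ is algebraic over $k(\pp)$.

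Thus the residue field of $u_i$ is algebraic over $k(\pp)$. But $u_i$ comes from a height one prime of a finitely generated birational extension of the universally catenary domain $R$. The dimension formula \cite[Theorem 15.6]{Mat} therefore shows that $\pp$ has height one. This is impossible, since $\jj\subseteq\pp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pole}]
We may assume $\varphi\ne0$. Let $w\in\Val^*$. If $E(w)>\beta w(f_0)$, then Propositions~\ref{prop:max} and~\ref{prop:hartogs} give $\psi(w)\le\beta w(f_0)$, and so
\[
pD_\varphi(w)=\psi(w)-A(w)\le(\beta+\delta_R)w(f_0).
\]
If $E(w)\le\beta w(f_0)$, the same bound holds because $pD_\varphi=E/(p-1)$. Hence
\[
\delta_\varphi\le\frac1p\,\delta_R+\Bigl(1-\frac1p\Bigr)\delta_{\varphi'}.
\]
The theorem follows by induction on $n$, starting from the zero functional of length zero.
\end{proof}

\section{Log canonicity}\label{sec:lc}

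In this section, we reduce the case of pairs of arbitrary index to Corollary~\ref{cor:A}. An index one cover may be inseparable, so we use the full $\Z$-graded log canonical ring instead.

\begin{thm}\label{thm:main}
Let $S$ be an $F$-finite Noetherian normal local domain, and put $X:=\Spec S$. Let $\Delta=\sum_\Gamma(1-1/m_\Gamma)\Gamma$, with $m_\Gamma\in\Z_{>0}$, be a $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier. If $(S,\Delta)$ is quasi-$F$-split, then $(X,\Delta)$ is log canonical.
\end{thm}

\begin{proof}
Let $Q$ be the fraction field of $S$, and put $K:=Q(t)$ for a variable $t$. Let $\Gamma$ be a prime divisor on a normal integral scheme $Y$ that is proper and birational over $X$. Let $k_\Gamma$ and $b_\Gamma$ be the coefficients of $\Gamma$ in $K_Y$ and in the pullback of $K_X+\Delta$, respectively. We must prove $1+k_\Gamma-b_\Gamma\ge0$. Define a valuation $w_\Gamma$ on $K$ by
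\[
w_\Gamma\Bigl(\sum a_mt^m\Bigr):=\min_m\{\ord_\Gamma(a_m)+mb_\Gamma\}.
\]

\emph{Step 1. The ring $R$.}

Put
\[
R:=\bigoplus_{m\in\Z}S\bigl(\lfloor m(K_X+\Delta)\rfloor\bigr)\,t^m\subseteq Q[t^{\pm1}].
\]
Since $K_X+\Delta$ is $\Q$-Cartier, $R$ is finite over a Laurent polynomial ring in one variable over $S$, and every $w_\Gamma$ is nonnegative on $R$. Moreover, $R$ is the intersection of $Q[t^{\pm1}]$ with the valuation rings of the $w_\Gamma$ for $\Gamma\subset X$. Thus $R$ is an $F$-finite Noetherian normal domain with fraction field $K$. Its localization at a height one prime is either a localization of $Q[t^{\pm1}]$ or one of these valuation rings \cite[Theorem 12.3]{Mat}.

\emph{Step 2. The generator $T$.}

Let $\Tr\colon Q^{1/p}\to Q$ be induced by the trace map $F_*\mathcal O_X(K_X)\to\mathcal O_X(K_X)$. By duality, it also induces the trace map of $Y$, which generates $\mathcal Hom(F_*\mathcal O_Y(K_Y),\mathcal O_Y(K_Y))$ at the generic point of $\Gamma$ (see \cite[Section 2]{BST}). Lemma~\ref{lem:nu} therefore gives $\nu_{\ord_\Gamma}(\Tr)=(1-1/p)(1+k_\Gamma)$.

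Define a $K$-linear map $T\colon K^{1/p}\to K$ by
\[
T\bigl((at^m)^{1/p}\bigr):=
\begin{cases}
\Tr(a^{1/p})\,t^{1+(m-1)/p}&\text{if }m\equiv1\pmod p,\\
0&\text{otherwise,}
\end{cases}
\qquad(a\in Q).
\]
Computing on monomials, we get
\begin{equation}\label{eq:ld}
\nu_{w_\Gamma}(T)=\nu_{\ord_\Gamma}(\Tr)-(1-1/p)b_\Gamma=(1-1/p)(1+k_\Gamma-b_\Gamma).
\end{equation}
The map $T$ generates the module of linear maps $Q[t^{\pm1}]^{1/p}\to Q[t^{\pm1}]$. If $\Gamma\subset X$, then $1+k_\Gamma-b_\Gamma=1/m_\Gamma$, and this is the positive generator of the value group of $w_\Gamma$. By Lemma~\ref{lem:nu}(2), $T$ is thus a generator at every height one prime of $R$. Since $\Hom_R(R^{1/p},R)$ is reflexive, $T$ generates it. So we are in the situation of Convention~\ref{conv}, and \eqref{eq:ld} reads
\[
A(w_\Gamma)=1+k_\Gamma-b_\Gamma.
\]

\emph{Step 3. The Witt functional.}

By localization, a quasi-$F$-splitting of $(S,\Delta)$ extends to a Witt functional $\varphi_0\colon W_n(Q)\to Q$ with $\varphi_0(1)=1$. For every prime divisor $\Gamma\subset X$, it satisfies
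\begin{equation}\label{eq:pair}
\ord_\Gamma(\alpha)\ge-(1-1/m_\Gamma)\quad\Longrightarrow\quad\ord_\Gamma(\varphi_0(\alpha))\ge0.
\end{equation}

The ring $W_n(Q[t^{\pm1}])$ is graded by $p^{1-n}\Z$: a Witt vector has degree $k$ if its $i$-th component is homogeneous of degree $p^ik$ for all $i$. For $k\in\Z$, the part of degree $k$ is $W_n(Q)[t]^k$. The ring $W_n(R)$ is a graded subring. Define an additive map $\varphi$ by
\[
\varphi(\alpha[t]^{pm}):=\varphi_0(\alpha)\,t^m\qquad(\alpha\in W_n(Q),\ m\in\Z),
\]
and by zero in degrees outside $p\Z$. The identity $\varphi([r^p]\,\cdot\,)=r\varphi(\,\cdot\,)$ is clear for monomials $r$. It follows for all $r\in Q[t^{\pm1}]$, because $r\mapsto[r^p]$ is additive modulo $p$. Hence $\varphi$ extends to a Witt functional on $W_n(K)$, and $\varphi(1)=1$.

We check that $\varphi$ is integral. Let $\alpha[t]^{pm}\in W_n(R)$, and let $\Gamma\subset X$ be a prime divisor with uniformizer $\pi$. Then $\ord_\Gamma(\alpha)+mb_\Gamma\ge0$. Put $l:=\lfloor mb_\Gamma\rfloor$. Since $b_\Gamma\in m_\Gamma^{-1}\Z$, we have $mb_\Gamma-l\le1-1/m_\Gamma$. So \eqref{eq:pair} applies to $[\pi^{pl}]\alpha$ and gives $\ord_\Gamma(\varphi_0(\alpha))+l\ge0$. As this holds for all $\Gamma\subset X$, we get $\varphi_0(\alpha)t^m\in R$.

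By Corollary~\ref{cor:A}, we conclude that $1+k_\Gamma-b_\Gamma=A(w_\Gamma)\ge0$ for every prime divisor $\Gamma$ over $X$.
\end{proof}

\begin{eg}\label{eg:coeff}
Theorem~\ref{thm:main} fails for arbitrary coefficients. Let $S:=\overline{\mathbb F}_p[x,y]_{(x,y)}$, and let $\Delta$ be $1/(p+1)$ times the sum of $2p+3$ distinct lines through the origin. Since $\lfloor p\Delta\rfloor=0$, any $F$-splitting of $S$ shows that $(S,\Delta)$ is quasi-$F$-split with $n=1$. However, $\Delta$ has multiplicity greater than two at the origin, so the pair is not log canonical.
\end{eg}

\begin{thebibliography}{KTT$^+$24b}

\bibitem[Bau26]{Bau}
J.~Baudin, \emph{On the global and local geometry of quasi-$F$-split varieties with trivial canonical bundle}, arXiv:2607.20272 (2026).

\bibitem[Ber90]{Ber}
V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. \textbf{33}, Amer. Math. Soc., 1990.

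\bibitem[BST15]{BST}
M.~Blickle, K.~Schwede, and K.~Tucker, \emph{$F$-singularities via alterations}, Amer. J. Math. \textbf{137} (2015), 61--109.

\bibitem[Can17]{Can}
E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002 (2017).

\bibitem[ELS03]{ELS}
L.~Ein, R.~Lazarsfeld, and K.~E. Smith, \emph{Uniform approximation of Abhyankar valuation ideals in smooth function fields}, Amer. J. Math. \textbf{125} (2003), 409--440.

\bibitem[HW02]{HW}
N.~Hara and K.-i. Watanabe, \emph{$F$-regular and $F$-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002), 363--392.

\bibitem[KTT$^+$24a]{KTTWYY2}
T.~Kawakami, T.~Takamatsu, H.~Tanaka, J.~Witaszek, F.~Yobuko, and S.~Yoshikawa, \emph{Quasi-$F$-splittings in birational geometry II}, Proc. Lond. Math. Soc. (3) \textbf{128} (2024), e12593.

\bibitem[KTT$^+$24b]{KTTWYY3}
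T.~Kawakami, T.~Takamatsu, H.~Tanaka, J.~Witaszek, F.~Yobuko, and S.~Yoshikawa, \emph{Quasi-$F$-splittings in birational geometry III}, arXiv:2408.01921 (2024).

\bibitem[KTT$^+$25]{KTTWYY1}
T.~Kawakami, T.~Takamatsu, H.~Tanaka, J.~Witaszek, F.~Yobuko, and S.~Yoshikawa, \emph{Quasi-$F$-splittings in birational geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{58} (2025), 665--748.

\bibitem[KTY22]{KTY1}
T.~Kawakami, T.~Takamatsu, and S.~Yoshikawa, \emph{Fedder type criteria for quasi-$F$-splitting I}, arXiv:2204.10076 (2022).

\bibitem[KTY25]{KTY2}
T.~Kawakami, T.~Takamatsu, and S.~Yoshikawa, \emph{Fedder type criteria for quasi-$F$-splitting II}, arXiv:2511.17270 (2025).

\bibitem[Kun76]{Kun}
E.~Kunz, \emph{On Noetherian rings of characteristic $p$}, Amer. J. Math. \textbf{98} (1976), 999--1013.

\bibitem[Mat86]{Mat}
H.~Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

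\bibitem[Roc70]{Roc}
R.~T. Rockafellar, \emph{Convex analysis}, Princeton Univ. Press, 1970.

\bibitem[STY26]{STY}
K.~Sato, S.~Takagi, and S.~Yoshikawa, \emph{Quasi-$F$-splitting versus log canonicity}, arXiv:2607.02218 (2026).

\bibitem[Ser58]{Ser}
J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, 24--53.

\bibitem[Tak06]{Tak}
S.~Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. \textbf{128} (2006), 1345--1362.

\bibitem[Tem16]{Tem}
M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, Nonarchimedean and tropical geometry, Simons Symp., Springer, 2016, 195--285.

\bibitem[Yob19]{Yob}
F.~Yobuko, \emph{Quasi-Frobenius splitting and lifting of Calabi--Yau varieties in characteristic $p$}, Math. Z. \textbf{292} (2019), 307--316.

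\end{thebibliography}

\end{document}
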